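\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\title{Closing flats of zero width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold with a $C^\infty$ metric of nonpositive curvature. We call a flat in its universal cover \emph{null} if the Ricci curvature vanishes on its tangent vectors. Fat flats are null, but nullity is a condition along the flat alone. We prove, in every dimension, that a null $k$-flat forces a closed $k$-flat in $M$, which can be chosen null unless $\pi_1(M)$ contains $\Z^{k+1}$. When $k$ is the largest dimension of a flat, we prove that every null $k$-flat is parallel to one of finitely many closed ones. Finally, we show by an example that the alternative in the first result is necessary, even for fat flats.
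\end{abstract}

\maketitle

\section{Introduction}

Free abelian subgroups of the fundamental group of a closed nonpositively curved manifold give rise to flats in its universal cover. It is natural to ask which flats, conversely, give rise to abelian subgroups. Throughout, $M$ is a closed connected $n$-manifold with a $C^\infty$ metric of nonpositive sectional curvature, $X$ is its universal cover, and $\Gamma=\pi_1(M)$. A $k$-flat in $X$ is \emph{periodic} if a subgroup $\Z^k<\Gamma$ acts on it as a lattice of translations. It then projects to an immersed, totally geodesic flat torus.

Eberlein asked whether a $k$-flat forces a periodic one (see \cite{BM}). This is so for real analytic metrics \cite{BS} and for flats of codimension one \cite{S}. Constantine, Lafont, McReynolds and Thompson \cite[Theorem B]{CLMT}, extending work of Cao and Xavier on surfaces \cite{CX}, treated \emph{fat} flats, which have a neighborhood isometric to the product of $\R^k$ with a Euclidean ball. Their argument needs the ball to have positive radius. In this paper we remove the neighborhood altogether, and we drop the condition on the curvature of planes normal to the flat.

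We call a tangent vector $v$ \emph{null} if $\operatorname{Ric}(v,v)=0$, and a flat or geodesic \emph{null} if all its tangent vectors are. Thus the null geodesics are those of the largest possible rank $n$. Fat flats are null. So are flats with a neighborhood isometric to $\R^k\times U$, where $U$ is any Riemannian manifold, and flats along which the curvature tensor vanishes. Our first result is a closing theorem for this class.

\begin{thmx}\label{thmA}
Suppose that $X$ contains a null $k$-flat $F$. Then $X$ contains a periodic $k$-flat. Moreover, at least one of the following holds:
\begin{enumerate}
\item some limit of $\Gamma$-translates of $F$ is parallel to a periodic null $k$-flat;
\item $\Gamma$ contains $\Z^{k+1}$.
\end{enumerate}
\end{thmx}

In the top dimension we can close \emph{every} null flat.

\begin{thmx}\label{thmB}
Suppose that $X$ contains no $(k+1)$-flat. Then there are finitely many periodic null $k$-flats such that every null $k$-flat is parallel to a $\Gamma$-translate of one of them.
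\end{thmx}

The group $\Gamma$ is word hyperbolic exactly when $X$ contains no $2$-flat \cite[III.H.1.5]{BH}, so we obtain the following.

\begin{corx}\label{corC}
If $\Gamma$ is word hyperbolic, then $M$ has finitely many closed null geodesics such that every null geodesic in $X$ is parallel to a lift of one of them.
\end{corx}

The twisted cylinders of \cite[Theorem A]{CLMT} show that ``parallel to'' cannot be replaced by ``equal to''. Corollary \ref{corC} is the analogue, in all dimensions, of Katok's question whether zero curvature geodesics on surfaces of higher genus are closed (see \cite{RRW,BM}). Wu \cite{Wu} answered that question when the set of negative curvature has finitely many components, and Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW} recently proved that such geodesics have Liouville measure zero. Some smoothness is needed, since Qiu \cite{Q} has a $C^{3,1/3}$ surface on which the corollary fails.

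Alternative (2) cannot be removed from Theorem \ref{thmA}.

\begin{thmx}\label{thmD}
For each $k\ge1$ there is a closed nonpositively curved manifold of dimension $k+2$ whose universal cover contains a fat $k$-flat, but no periodic null $k$-flat.
\end{thmx}

In particular, the additional assertion in \cite[Theorem B]{CLMT}, that the closed flat is again fat, does not hold in general. The step affected is Lemma 4.7 of the arXiv version: the convex hull of a fat flat need not be flat. Our proofs do not use the results of \cite{CLMT}.

The statement one would like is that every null flat is parallel to a subflat of a periodic flat. Theorem \ref{thmB} proves this for flats of the largest dimension. For the others we obtain only Theorem \ref{thmA}, and the general statement remains open.

The proof of Theorem \ref{thmA} falls into three parts. In Section \ref{sec:minimal} we show that a minimal set of null flats lies in a manifold along which nullity persists to infinite order. This uses tangent spaces of closed sets in the spirit of Glaeser \cite{Gl}, and serves as a substitute for fatness. (Infinite-order vanishing of curvature plays a different role in \cite{LL}.) In Section \ref{sec:count} we show that the minimal set has subpolynomial complexity. Otherwise its flats cross so often that we can thicken them, from an infinitesimal width to a definite one. The basic thickening step is that of \cite{CX,CLMT}, and obtaining extra invariance from shearing is an idea of Ratner (see \cite{Mo}). In Section \ref{sec:closing} low complexity produces commuting elements of $\Gamma$. Theorem \ref{thmB} is proved in Section \ref{sec:asymptotic}, using Yomdin's reparametrization technique \cite{Y}, and Theorem \ref{thmD} in Section \ref{sec:example}.

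\section{Preliminaries}

\subsection{Null vectors}

\begin{lem}\label{lem:null}
{\rm(a)} If $v$ is null, then $R(v,\cdot)=0$. {\rm(b)} A geodesic in $X$ which is parallel to a null geodesic is null.
\end{lem}

\begin{proof}
(a) For each $w$, the nonpositive quadratic form $u\mapsto\langle R(w,u)u,w\rangle$ vanishes at $v$, so $v$ is in its kernel. Hence $\langle R(v,a)b,c\rangle$ is alternating in $a,b,c$, and it vanishes by the first Bianchi identity.

(b) Let $\gamma_s$, $0\le s\le1$, be the lines of a flat strip, with $\gamma_0$ null. Their Busemann functions $b^\pm$ are convex and $C^2$, and the Hessians solve the Riccati equation \cite{HI}. Normalize so that $b=b^++b^-\ge0$ vanishes on the strip. Along $\gamma_0$ the Hessian of $b$ is zero. Put $p_s=\gamma_s(t)$ and fix $s<1$. For $q$ near $p_s$, let $q'=\exp_{p_1}\big((1-s)^{-1}\exp_{p_1}^{-1}q\big)$. Then $d(q',p_0)=O(d(q,p_s))$, and convexity gives $b(q)\le(1-s)b(q')=o(d(q,p_s)^2)$. So the Hessians of $b^\pm$ vanish along $\gamma_s$, and the Riccati equation shows that $\gamma_s$ is null. Now let $s\to1$.
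\end{proof}

\subsection{The frame bundle}

Let $N$ be the bundle of orthonormal frames $f\colon\R^n\to T_pM$, and let $\fg=\R^n\oplus\mathfrak{so}(n)$. Each $a=(y,A)\in\fg$ defines a vector field $E_a$ on $N$: the horizontal lift of $fy$, plus the generator of $f\mapsto f\exp(tA)$. Let $\Phi_a$ be its time-one map. We use these fields to identify every tangent space of $N$ with $\fg$ and to define a metric on $N$. We write $y$ for $(y,0)$ and $A$ for $(0,A)$. If $R_f(x,y)\in\mathfrak{so}(n)$ is the curvature in the frame $f$, then the bracket of the fields at $f$ is
\begin{equation}\label{eq:bracket}
[(x,A),(y,B)]_f=\big(Ay-Bx,\ [A,B]-R_f(x,y)\big).
\end{equation}
Every smooth map $q(r,u)$ into $N$ satisfies
\begin{equation}\label{eq:structure}
\partial_r(\partial_uq)-\partial_u(\partial_rq)=[\partial_uq,\partial_rq]_q .
\end{equation}
We say that $x\in\R^n$ is null at $f$ if $R_f(x,\cdot)=0$. If $x$ is null along an orbit of $E_x$, then \eqref{eq:structure} shows that the derivative of $\Phi_x$ along that orbit is the unipotent map
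\[
U_x(y,A)=(y+Ax,A).
\]

\begin{lem}\label{lem:shadow}
Let $v\in\R^n$ be a unit vector and $t\ge1$. Let $c_1,c_2$ be curves in $N$, defined on an interval $[0,s]\subset[0,t]$, such that $|\dot c_i-v|$, $|R_{c_1}(v,\cdot)|$ and $d(c_1(0),c_2(0))$ are at most $\eps$. If $t^4\eps$ is sufficiently small, then $d(c_1,c_2)\le Ct^2\eps$ throughout.
\end{lem}

\begin{proof}
While the curves are close, write $c_2=\Phi_b(c_1)$ with $b=(y,B)$ small. Then $\dot b$ is a smooth function of $c_1,\dot c_1,\dot c_2,b$, and by \eqref{eq:structure}
\begin{equation}\label{eq:bdot}
\dot b=\dot c_2-\dot c_1+[b,\dot c_1]_{c_1}+O\big(|b|^2+|b|\,|\dot c_2-\dot c_1|\big).
\end{equation}
Thus $\dot b=(Bv,0)+O(\eps+|b|^2)$. Integrating first for $B$ and then for $y$ gives $\sup|b|\le Ct^2(\eps+\sup|b|^2)$. The lemma follows by continuity.
\end{proof}

\section{Minimal sets of null flats}\label{sec:minimal}

In this section we find the infinitesimal substitute for a flat neighborhood. Let $\cF_k\subset N$ be the compact set of frames $f$ for which $f(\R^k)$ is tangent to the projection of a null $k$-flat. Since $U_xx'=x'$ for $x,x'\in\R^n$, the maps $\Phi_x$, $x\in\R^k$, define an action of $\R^k$ on $\cF_k$. We fix a minimal set $\Lambda$ of this action.

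Let $V$ be the set of $x\in\R^n$ which are null on $\Lambda$ and whose flow preserves $\Lambda$. For the same reason these flows commute on $\Lambda$. Hence $V$ is a subspace, of dimension $l\ge k$, which acts minimally on $\Lambda$, and its orbits project to null $l$-flats. Fix a $V$-invariant probability measure $\mu$ on $\Lambda$. By minimality it has full support.

Let $I$ be the ideal of smooth functions on $N$ which vanish on $\Lambda$. For $f\in\Lambda$ put
\[
\fz(f)=\{a\in\fg: E_ah(f)=0\text{ for all }h\in I\}.
\]

\begin{lem}\label{lem:z}
The space $\fz=\fz(f)$ is independent of $f\in\Lambda$ and contains $V$. If $a=(y,A)$ and $b$ lie in $\fz$, then $E_aI\subset I$, $AV\subset\fz$, and $[a,b]_f\in\fz$ for all $f\in\Lambda$.
\end{lem}

\begin{proof}
We have $\fz(\Phi_xf)=U_x\fz(f)$ for $x\in V$. The dimension of $\fz(f)$ is therefore invariant. It is upper semicontinuous, hence constant by minimality, and so $\fz(f)$ is continuous in $f$. As $t\to\infty$, the subspace $U_{tx}\fz(f)$ converges to a $U_x$-invariant one, because its Pl\"ucker coordinates are polynomials in $t$. So $U_x\fz(f)=\fz(f)$ whenever $f$ is recurrent for the flow of $x$. Such points are dense, by Poincar\'e recurrence. Hence $\fz(f)$ is constant along orbits, and therefore constant. The remaining assertions follow at once.
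\end{proof}

The vector $Ax$ is the direction in which two nearby flats shear apart. The next lemma, which uses the sign of the curvature, says that it is again null.

\begin{lem}\label{lem:shear}
If $a=(y,A)\in\fz$ and $x\in V$, then $z=Ax$ is null on $\Lambda$.
\end{lem}

\begin{proof}
We regard $R(p,q)$, for $p,q\in\R^n$, as a function on $N$. Let $(y',B)\in\fz$. The components of $R(x,\cdot)$ lie in $I$, so $E_{y'}R(x,\cdot)=-R(Bx,\cdot)$ on $\Lambda$, and similarly for $a$. The second Bianchi identity now gives
\[
E_xR(y,y')=-R(Ax,y')-R(y,Bx)\quad\text{on }\Lambda.
\]
This holds for any two elements of $\fz$, including $Ax$ and $Bx$. Hence $E_x^3R(y,y')=0$ on $\Lambda$. A bounded polynomial is constant, so the right side above vanishes. In particular, $R(z,y')=0$ on $\Lambda$ whenever $(y',B)\in\fz$ and $Bx=0$.

Fix $f\in\Lambda$ and put $w=R_f(z,y)z$. The element $[z,[z,a]_f]_f=(w,R_f(z,Az))$ lies in $\fz$, and its second component kills $x$. So $R_f(z,w)=0$, and $|w|^2=\langle R_f(z,w)z,y\rangle=0$. Thus
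\begin{equation}\label{eq:zy}
R(z,y)z=0\quad\text{on }\Lambda.
\end{equation}

Now let $J_{q,q'}=-\langle R(q,x)x,q'\rangle$. The function $J_{q,q}$ is nonnegative and vanishes on $\Lambda$. At points of $\Lambda$ its differential vanishes, and its Hessian $(b,c)\mapsto E_bE_cJ_{q,q}$ is positive semidefinite, with $\fz$ in its kernel. As $y+A\in\fz$, we get
\begin{equation}\label{eq:hess}
E_yE_yJ_{q,q}=E_AE_AJ_{q,q}=-2\langle R(q,z)z,q\rangle\quad\text{on }\Lambda.
\end{equation}
For $p,p',q,q'\in\R^n$ define
\[
u(p,p',q,q')=\int E_pE_{p'}J_{q,q'}\,d\mu .
\]
This is symmetric in $p,p'$ and in $q,q'$, and $u(p,p,q,q)\ge0$. By the second Bianchi identity, $E_{p'}J_{q,q'}-E_qJ_{p',q'}=E_xh$ for a smooth function $h$ on $N$. Since $[E_p,E_x]=0$ on $\Lambda$ and $\mu$ is invariant, $\int E_pE_xh\,d\mu=0$. So $u$ is totally symmetric. By \eqref{eq:zy} and \eqref{eq:hess}, $u(y,y,y,y)=0$. Therefore
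\[
0\le u(y+sq,y+sq,y-sq,y-sq)=-2s^2u(y,y,q,q)+s^4u(q,q,q,q)
\]
for all $s$, which forces $u(y,y,q,q)=0$. By \eqref{eq:hess}, the nonpositive function $\langle R(q,z)z,q\rangle$ has integral zero. It therefore vanishes on $\Lambda$.
\end{proof}

Let $W$ be the space of $z\in\R^n$ which are orthogonal to $V$, lie in $\fz$, and are null on $\Lambda$. We have shown that
\begin{equation}\label{eq:AV}
AV\subset V\oplus W\quad\text{for all }(y,A)\in\fz .
\end{equation}

\begin{lem}\label{lem:flat}
There are a smooth vector-valued function $G$ vanishing on $\Lambda$, a constant $C$, and a positive function $\omega(D)$ which is $O(D^m)$ for every $m$, such that the following hold in the $D$-neighborhood of $\Lambda$, for small $D$.
\begin{itemize}
\item[(a)] $|E_aG|+|R(v,\cdot)|\le C(|G|+\omega(D))$ for all unit $a\in\fz$ and $v\in V\oplus W$.
\item[(b)] If $d(f,f')\le D$, there is $a\in\fz$ with $|a|\le Cd(f,f')$ and $d(f',\Phi_af)\le C(|G(f)|+|G(f')|+\omega(D))$.
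\end{itemize}
\end{lem}

\begin{proof}
By compactness, choose $G$ with components in $I$ and $\ker dG=\fz$ along $\Lambda$. If $f,f'$ are close to $\Lambda$ and to each other, we can write $f'=\Phi_b\Phi_af$ with $a\in\fz$, $b\in\fz^\perp$ and $|a|+|b|\le Cd(f,f')$. As $dG$ is injective on $\fz^\perp$,
\begin{equation}\label{eq:b}
|b|\le C\,|G(f')-G(\Phi_af)|.
\end{equation}
Take $f\in\Lambda$ nearest to $f'$, and let $h\in I$. All the functions $E_a^jh$ lie in $I$, so Taylor's formula gives $h(\Phi_af)=O(|a|^m)$ for every $m$, uniformly in $f$. The same holds for $G$. Hence $|h(f')|\le C_h|G(f')|+O(d(f',\Lambda)^m)$, with $C_h$ independent of $m$. Applying this to finitely many $h$ gives (a), in any fixed multiple of the $D$-neighborhood. Part (b) follows from \eqref{eq:b}, (a) and Gronwall's inequality.
\end{proof}

\section{Thickening and counting}\label{sec:count}

Let $B_t$ denote the closed ball of radius $t$ about $0$ in $V$. The goal of this section is the following.

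\begin{prop}\label{prop:count}
Let $\delta,\eps_0>0$. For all large $T$, the set $\Lambda$ is a union of at most $T^\delta$ classes with the following property. If $f,f'$ lie in one class, there is $\tau\in O(V)$ with $d(\Phi_{\tau x}f',\Phi_xf)\le\eps_0$ for all $x\in B_T$.
\end{prop}

The idea is as follows. We count long thin flat boxes lying near $\Lambda$. Either few of them merge when we shorten them by a large factor, or many pairs overlap and cover a thicker box. The second case costs only a constant factor in the count. It cannot occur too often, since a box of definite thickness would enlarge $V$.

\subsection{Corridors}

In this section $C$ denotes constants depending only on $M$ and $\Lambda$. We fix a small $\rho>0$ depending only on $M$, a large $\lambda$, a number $\kappa>0$ which is small in terms of $\lambda$, and exponents $m$ and $Q$. Then we take $D$ sufficiently small and put $T=D^{-m}$.

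A \emph{stage} is a triple $(\cC,t,\eta)$ with $1\le t\le T$ and $D^Q\le\eta\le D^2/16$, where $\cC\subset W$ is an ellipsoid centered at $0$ whose semi-axes lie in $[\sqrt\eta,\rho]$. We write $|\cdot|_\cC$ for the norm with unit ball $\cC$, and put $\eps=\omega(D)/\eta$. Note that $\eps$ is smaller than every power of $D$. A \emph{corridor} of this stage is a map
\[
P\colon B_{10t}\times\cC\to N,\qquad P(x,z)=\Phi_z(p(x)),
\]
where $p$ is smooth and
\[
\|dp-\mathrm{id}\|\le\eps,\qquad |G\circ p|\le\eps,\qquad d(P(x,z),\Lambda)\le D-\sqrt\eta\ \text{ for all }(x,z).
\]
By Lemma \ref{lem:flat}(a), \eqref{eq:structure} and Gronwall's inequality, $|G\circ P|\le C\eps$ and $\|dP-\mathrm{id}\|\le C\eps$. Two consequences will be used repeatedly. First,
\begin{equation}\label{eq:add}
d\big(\Phi_{z'}P(x,z),P(x,z+z')\big)\le C\eps\quad\text{when }z,\,z+z'\in\cC .
\end{equation}
Second, as $\rho$ is small, $P$ is $2$-bi-Lipschitz on sets of diameter at most $2\rho$. So if two paths in the domain start within $\rho$ of each other, and their images stay within $\eta'\ll\rho$, then the paths stay within $2\eta'$. We call this \emph{local injectivity}.

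We say that $P'$ is \emph{$(\eta',\kappa',s)$-close} to $P$ if there are $\tau\in O(V)$ and an affine map $o\colon V\to W$, the \emph{offset}, such that
\[
o(B_s)\subset\kappa'\cC,\qquad d\big(P'(\tau x,0),P(x,o(x))\big)\le\eta'\quad\text{for }x\in B_s .
\]
We use the same terms for translates $P(x_0+\cdot\,,\cdot)$ of corridors.

\begin{lem}\label{lem:extend}
Let $P,P'$ be translates of corridors of one stage, both defined over $B_{Ls}$, where $L\ge1$. Let $D\eta\le\eta'\le\eta$ and $\kappa\le\kappa'\le1/(3L)$. If $P'$ is $(\eta',\kappa',s)$-close to $P$, then it is $(C\eta',3L\kappa',Ls)$-close to $P$.
\end{lem}

\begin{proof}
Let $\tau,o$ be as in the definition, and put $z_0=o(0)$. Lemma \ref{lem:flat}(b) gives $a=(y,A)\in\fz$ with $|a|\le C\eta'$ and $d(P'(0,0),\Phi_aP(0,z_0))\le C\eps$. By \eqref{eq:AV}, $A|_V=A_0+\beta$ with $A_0\in\mathfrak{so}(V)$ and $\beta\colon V\to W$. Put $\tau_1=\exp(-A_0)$ and $o_1(x)=z_0+\beta x$. Let $s_1\le Ls$ be maximal with $o_1(B_{s_1})\subset\cC$, so that $\|\beta\|s_1\le\rho$.

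For $x\in B_{s_1}$, put $x(r)=\exp(-rA_0)x$ and define $q$ on $[0,1]^2$ by
\[
q(0,u)=P(ux,z_0),\qquad\partial_rq=a+u\beta x(r).
\]
Since $|\beta x(r)-\beta x|\le C\eta'$, Gronwall's inequality gives
\[
d\big(q(r,u),P(ux,z_0+ru\beta x)\big)\le C\eta'.
\]
In particular $q$ stays within $D$ of $\Lambda$. As $\partial_rq\in\fz$, Lemma \ref{lem:flat}(a) gives $|G\circ q|\le C\eps$, and hence $|R_q(v,\cdot)|\le C\eps$ for unit $v\in V$. By \eqref{eq:structure}, $\zeta=\partial_uq$ satisfies
\[
\partial_r\zeta=\beta x(r)+[\zeta,\,a+u\beta x(r)]_q .
\]
The function $x(r)$ solves this equation up to $O(\eps|x|)$, because $\beta x(r)-Ax(r)=-A_0x(r)$. So $\zeta=x(r)+O(\eps|x|)$. Lemma \ref{lem:shadow} now applies to the curves $q(1,u)$ and $P'(u\tau_1x,0)$, after rescaling $u$, and shows that they stay within $CT^2\eps\le\eta'$. We conclude that
\[
d\big(P'(\tau_1x,0),P(x,o_1(x))\big)\le C\eta'\quad\text{for }x\in B_{s_1}.
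\]

For $|x|\le\min(s,s_1)$, put $x'=\tau^{-1}\tau_1x$. Then $P(x,o_1(x))$ is within $C\eta'$ of $P(x',o(x'))$, and local injectivity gives $|o_1(x)-o(x')|\le C\eta'$. Since the semi-axes of $\cC$ are at least $\sqrt\eta$, we get $o_1(x)\in2\kappa'\cC$. It follows that $s_1\ge s$ and $\beta(B_s)\subset2\kappa'\cC$. Hence $o_1(B_{Ls})\subset3L\kappa'\cC\subset\cC$, and $s_1=Ls$.
\end{proof}

\subsection{The inductive step}

A family of corridors is \emph{separated} if no member is $(\eta,\kappa,t)$-close to another. Let $\cS(\cC,t,\eta)$ be the largest size of a separated family. By Lemma \ref{lem:shadow}, the points $P(0,0)$ of such a family are $\eta/(Ct^4)$-separated. So
\begin{equation}\label{eq:trivial}
\cS(\cC,t,\eta)\le C(t^4/\eta)^{\dim N}.
\end{equation}

\begin{lem}\label{lem:step}
There are constants $K\ge4$ and $c\in(0,1)$, depending only on $M$ and $\Lambda$, and a constant $C_\lambda$ independent of $m,Q,D$, with the following property. Suppose that $t\ge1/D$, that $\eta\ge KD^Q$, and that the semi-axes of $\cC$ are at most $\rho/2$. Then one of the following holds:
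\begin{itemize}
\item[(i)] $\cS(\cC,t,\eta)\le2\,\cS(\cC,t/\lambda,\eta/K)$;
\item[(ii)] $\cS(\cC,t,\eta)\le C_\lambda\,\cS(\cC',ct,\eta/K)$ for an ellipsoid $\cC'$ with $\frac12\cC\subset\cC'\subset2\cC$ and $\operatorname{vol}\cC'\ge(1+\kappa/8)\operatorname{vol}\cC$.
\end{itemize}
\end{lem}

\begin{proof}
The constants $C$ below do not depend on $K$, which we take large compared with them. Let $\Sigma$ be a separated family of the largest size. Call $P'\in\Sigma$ a \emph{partner} of $P\in\Sigma$ if $P'\ne P$ and $P'$ is $(\eta/K,\kappa,t/\lambda)$-close to $P$. The members without partners restrict to a separated family of stage $(\cC,t/\lambda,\eta/K)$. So (i) holds unless half of the members have partners, which we now assume.

\smallskip\noindent\emph{Thickening.} By Lemma \ref{lem:extend}, a partner $P'$ is $(\eta,6\lambda\kappa,2t)$-close to $P$, say with offset $o$. Since $\Sigma$ is separated, the maximum of $|o|_\cC$ on $B_t$ exceeds $\kappa$. In particular $W\ne0$. Let $x_P\in B_t$ attain the maximum, and put $\theta=1/(8\dim W)$ and $c=\theta/80$. The linear part of $o$ has norm at most $|o(x_P)|_\cC/t$. Approximating $o(x_P)$ by a point of a grid, we find one vector $z$, with $\nu=|z|_\cC\in[\kappa/2,7\lambda\kappa]$, such that for at least $\#\Sigma/C_\lambda$ members $P$,
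\[
|o(x)-z|_\cC\le\theta\nu\quad\text{whenever }|x-x_P|\le20ct .
\]
We keep only these members. For such $x$, the set $\cC\cup(o(x)+\cC)$ contains the two $|\cdot|_\cC$-balls of radius $1-\theta\nu$ centered at $0$ and $z$. Put $\alpha=1-\theta\nu+\nu/2$, and take orthonormal coordinates for $|\cdot|_\cC$, centered at $z/2$, with first axis along $z$. The union of the two balls is
\[
\{w:|w|^2-\nu|w_1|\le\alpha(\alpha-\nu)\}.
\]
Since $|w_1|\ge w_1^2/\alpha$ for $|w_1|\le\alpha$, it contains the ellipsoid with first semi-axis $\alpha$ and other semi-axes $\sqrt{\alpha(\alpha-\nu)}$. Call this ellipsoid $z/2+\cC'$. Then
\[
\operatorname{vol}\cC'/\operatorname{vol}\cC=1+(\tfrac12-\theta\dim W)\nu+O(\nu^2)\ge1+\kappa/8 .
\]

Let $|x_1-x_P|\le10ct$. We claim that $x\mapsto P(x_1+x,z/2)$ generates a corridor of stage $(\cC',ct,\eta/K)$. The first two conditions hold because $\eps$ is replaced by $K\eps$. For $w\in\cC'$, the point $\Phi_wP(x_1+x,z/2)$ is within $C\eta$ of the image of $P$ if $z/2+w\in\cC$, and within $C\eta$ of the image of $P'$ otherwise, by \eqref{eq:add}. The third condition follows, since $\sqrt\eta-C\eta\ge\sqrt{\eta/K}$.

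\smallskip\noindent\emph{Counting.} For each $P$, let $x_1$ run through an $\eta$-separated subset of the ball $|x_1-x_P|\le10ct$ with at least $(t/\eta)^l/C$ points. Fix one of the resulting pairs $(P,x_0)$. Consider all pairs $(P_i,x_i)$ whose new corridor is $(\eta/K,\kappa,ct)$-close to that of $(P,x_0)$. We will show that there are at most $C(Kt/\eta)^l$ of them. A finite directed graph with in-degrees at most $\Delta$ has an independent set containing a fraction $1/(2\Delta+1)$ of its vertices, so this will prove (ii).

Applying $\Phi_{-z/2}$, we see that the translate of $P_i$ by $x_i$ is $(C\eta/K,2\kappa,ct)$-close to the translate of $P$ by $x_0$. By Lemma \ref{lem:extend} it is $(C\eta/K,18\kappa/c,3t)$-close, with some rotation $\tau_i$ and offset $o_i$. Put $u_i=-\tau_i^{-1}x_i\in B_{2t}$ and $\hat o_i(x)=o_i(u_i+x)$. Then
\[
d\big(P_i(\tau_ix,0),\,P(x_0+u_i+x,\hat o_i(x))\big)\le C\eta/K\quad\text{for }x\in B_t .
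\]
Divide the indices into at most $C(Kt/\eta)^l$ groups so that, within a group, $|u_i-u_j|\le\eta/K$ and $|\hat o_j-\hat o_i|_\cC\le\kappa$ on $B_t$. For $i,j$ in one group, \eqref{eq:add} gives
\[
d\big(P_j(\tau_jx,0),\,P_i(\tau_ix,\hat o_j(x)-\hat o_i(x))\big)\le C\eta/K\le\eta\quad\text{for }x\in B_t .
\]
As $\Sigma$ is separated, $P_i=P_j$. Local injectivity then gives $|\tau_ix-\tau_jx|\le C\eta/K$ on $B_t$. Hence $|x_i-x_j|=|\tau_iu_i-\tau_ju_j|<\eta$, and $x_i=x_j$. So each group contains at most one pair.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

Start at the stage with $\cC$ the ball of radius $D/4$, $t=T$ and $\eta=D^2/16$. Apply Lemma \ref{lem:step} until $t<1/D$ or some semi-axis of $\cC$ exceeds $\rho/2$. There are at most $\log T/\log\lambda$ steps of type (i). By the growth of the volume, there are at most $C_\lambda\log(1/D)$ steps of type (ii). So, after enlarging $C_\lambda$, we always have
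\[
\eta\ge T^{-C/\log\lambda}D^{C_\lambda},
\]
and we can choose $Q$ in advance so that the lemma applies at each step.

If the last stage has a semi-axis larger than $\rho/2$, then it has no corridors when $D$ is small. Otherwise let $D\to0$. Since $t\to\infty$ and $\eps\to0$, we obtain $f\in\Lambda$ and a nonzero $z\in W$ with $\Phi_{sz}\Phi_xf\in\Lambda$ for all $x\in V$ and $|s|\le1$. By minimality the flow of $z$ preserves $\Lambda$. So $z\in V$, which is a contradiction.

If instead $t<1/D$ at the last stage, we use \eqref{eq:trivial}. In both cases, the initial stage satisfies
\[
\cS\le T^{C/\log\lambda}D^{-C_\lambda}=T^{C/\log\lambda+C_\lambda/m}.
\]
Choose $\lambda$, and then $m$, so that the exponent is at most $\delta$. Each $f\in\Lambda$ defines a corridor of the initial stage, by $p(x)=\Phi_xf$. Take a maximal separated family of these. For every $f\in\Lambda$ there are then a member $f'$ and $\tau\in O(V)$ with $d(\Phi_{\tau x}f',\Phi_xf)\le D$ on $B_T$. Assigning $f$ to $f'$ defines the required classes, once $2D\le\eps_0$. \qed

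\section{Closing theorem for null flats}\label{sec:closing}

We use two standard results \cite[II.7.1 and II.7.8]{BH}. First, solvable subgroups of $\Gamma$ are finitely generated and virtually abelian. As $\Gamma$ is torsion free, nilpotent subgroups are therefore free abelian. Second, if $A\cong\Z^r$ is a subgroup, its minimal displacement set splits as $Y\times\R^r$. The group $A$ acts trivially on $Y$ and as a lattice on $\R^r$. Its centralizer preserves the splitting and acts on $\R^r$ by translations.

\begin{prop}\label{prop:close}
The group $\Gamma$ contains $\Z^k$. If it does not contain $\Z^{k+1}$, then some frame in $\Lambda$ defines a $k$-flat which is parallel to a periodic one.
\end{prop}

Theorem \ref{thmA} follows by choosing $\Lambda$ in the orbit closure of a frame along $F$ and applying Lemma \ref{lem:null}(b).

\begin{proof}
Fix $f\in\Lambda$, and let $\iota\colon V\to X$ be a lift of the corresponding flat. Choose $r_0\in(0,1)$ less than the injectivity radius of $M$. Put $\alpha=1/(10\dim N)$, choose an integer $j$ with $(j-1)\alpha>1/2$, and let $\eps_0=4^{-j}r_0$. Let $\cA(T)$ be the set of $g\in\Gamma$ for which there is an isometry $\tau_g$ of $V$ with
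\[
|\tau_g(0)|\le\sqrt T,\qquad\|d\tau_g-\mathrm{id}\|\le T^{-\alpha},\qquad d\big(g\iota(x),\iota(\tau_gx)\big)\le\eps_0\ \text{ on }B_T .
\]

\smallskip\noindent\emph{The set $\cA(T)$ is large.} Take $T^{l/2}/C$ points $x_i$ in $B_{\sqrt T/2}$, at mutual distances at least $1$. Apply Proposition \ref{prop:count} with radius $2T$ and $\delta=1/10$. Also cut $N$ into $O(T^{1/10})$ cells whose diameter is a small multiple of $T^{-\alpha}$. For large $T$, at least $T^{l/2-1/4}$ of the frames $\Phi_{x_i}f$ lie in one class and one cell. Fix one of them, with index $0$. For each of them we obtain $\tau_i\in O(V)$ and, by lifting, $g_i\in\Gamma$ such that
\[
d\big(g_i\iota(x_0+x),\iota(x_i+\tau_ix)\big)\le\eps_0\quad\text{on }B_{2T}.
\]
This distance is convex in $x$. So on $B_1$ it exceeds its value at $0$ by at most $\eps_0/T$. Since the two frames lie in one cell, we get $\|\tau_i-\mathrm{id}\|\le T^{-\alpha}$. The $g_i$ are distinct, so
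\begin{equation}\label{eq:many}
\#\cA(T)\ge T^{l/2-1/4}.
\end{equation}

\smallskip\noindent\emph{The set $\cA(T)\cup\cA(2T)$ generates an abelian group.} We use Bieberbach's commutator argument. A left-normed commutator of $j$ elements of this set is a word of length at most $4^j$. The same word in the isometries $\tau_g$ moves $0$ by $O(T^{1/2-(j-1)\alpha})=o(1)$, and its subwords move $0$ by $O(\sqrt T)$. Hence the commutator moves $\iota(0)$ by at most $4^j\eps_0+o(1)<2r_0$, and it is trivial. So the group is nilpotent, and therefore free abelian.

Let $A(T)\cong\Z^r$ be generated by $\cA(T)$. It acts on an $r$-flat as a lattice whose nonzero vectors have length at least $2r_0$. Elements of $\cA(T)$ have translation length at most $\sqrt T+1$. So $\#\cA(T)\le CT^{r/2}$, and \eqref{eq:many} gives $r\ge l\ge k$ for large $T$. This proves the first assertion.

\smallskip\noindent\emph{The groups stabilize.} Suppose that $\Gamma$ contains no $\Z^{k+1}$, so that $r=l=k$. Let $Z(T)$ be the centralizer of $A(T)$. Each of its elements has a nontrivial power in $A(T)$, or is trivial. Its action by translations on $\R^k$ is therefore faithful, and $Z(T)$ is abelian. It contains $A(2T)$, so $Z(T)\subset Z(2T)$. The reverse inclusion holds for the same reason. Hence, for all large $T$ of the form $2^i$, the sets $\cA(T)$ lie in a single group $Z\cong\Z^k$. Let $F_0$ be a $k$-flat translated by $Z$.

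The convex set $\{x\in V:d(\iota(x),F_0)\le d(\iota(0),F_0)+1\}$ contains $\tau_g(0)$ for each $g\in\cA(T)$. These points are $r_0$-separated and lie in $B_{\sqrt T}$. A convex set of bounded inradius contains only $O(T^{(k-1)/2})$ such points, since its width is bounded. By \eqref{eq:many}, our set contains arbitrarily large balls. Translate their centers into a compact set by elements of $Z$, and pass to a limit. We obtain a frame in $\Lambda$ whose flat stays at bounded distance from $F_0$, and so is parallel to it.
\end{proof}

\section{Null geodesics asymptotic to periodic flats}\label{sec:asymptotic}

To pass from minimal sets to all null flats we need the following result. For surfaces it is a consequence of work of Ruggiero \cite{Ru}; see \cite{RRW}.

\begin{prop}\label{prop:asym}
Let $F_0$ be a periodic flat and $\gamma$ a null geodesic in $X$. If $d(\gamma(t),F_0)$ is bounded for $t\le0$, then it is constant.
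\end{prop}

We will use the algebraic lemma of Yomdin and Gromov, in the form proved in \cite{Bu}.

\begin{thm}\label{thm:YG}
A compact semialgebraic subset of $[0,1]^p$ of dimension $d$ is the union of the images of finitely many $C^r$ maps defined on $[0,1]^d$, whose derivatives of orders $1,\dots,r$ are bounded by $1$. The number of maps is bounded in terms of $p$, $r$, and the number and degrees of the defining polynomials.
\end{thm}

\subsection{Proof of Proposition \ref{prop:asym}}

Suppose that the convex function $\phi(t)=d(\gamma(t),F_0)$ is not constant. Then it is nondecreasing, and $\phi(L)\ge\phi(0)+1$ for some $L$. For $q\in\{L,2L,\dots\}$, choose a translation $g_q\in\Gamma$ of $F_0$ so that the geodesics $\gamma_q(t)=g_q\gamma(t-q)$ meet a fixed compact set at time $0$. They are all backward asymptotic, so their mutual distances are nondecreasing. If $q<q'$, then $d(\gamma_q(q'),\gamma_{q'}(q'))\ge\phi(q'-q)-\phi(0)\ge1$. Thus, for $q<q'\le T$,
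\begin{equation}\label{eq:split}
d(\gamma_q(t),\gamma_{q'}(t))\le C\ \text{ for }t\le0,\qquad d(\gamma_q(T),\gamma_{q'}(T))\ge1 .
\end{equation}
We will contradict this by showing that two of these geodesics stay together.

We let $T\to\infty$ and pass to subsequences freely. A quantity is \emph{negligible} if it is $O(T^{-m})$ for every $m$. We work in the frame bundle $\tilde N$ of $X$, and write $\Phi^t=\Phi_{te_1}$. A \emph{patch} is a family of maps $\sigma\colon[0,1]^d\to\tilde N$, whose order of smoothness tends to infinity with $T$, with the following property. Writing $\partial_i\sigma=(y_i,A_i)$, the functions $y_i$, $A_i$, $TA_ie_1$ and each of their derivatives are at most $T^{o(1)}$.

We recall the interpolation inequality $\|u\|_{C^j}\le C\|u\|_{C^0}^{1-j/m}\|u\|_{C^m}^{j/m}$ on a cube. It shows that if $|u|\le T^{-a+o(1)}$ and every derivative of $u$ is at most $T^{o(1)}$, then every derivative is at most $T^{-a+o(1)}$.

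\smallskip\noindent\emph{Step 1: finding a patch.} For frames $f,f'$, let $H(f,f')$ be the second derivative at $t=0$ of the squared distance between the base points of $\Phi^tf$ and $\Phi^tf'$. This function is smooth, nonnegative and $\Gamma$-invariant. By the Jacobi equation, any map $\sigma$ satisfies
\begin{equation}\label{eq:H}
\partial_{s_i'}^2H(\sigma(s),\sigma(s'))\big|_{s'=s}\ge4|A_ie_1|^2 .
\end{equation}
By convexity and \eqref{eq:split}, the integral of $H$ along each pair $\gamma_q,\gamma_{q'}$ over $[-2T,-T]$ is at most $C/T$. So there is $t_0\in[-2T,-T]$ such that $\sum_{q,q'\le T}H(f_q,f_{q'})\le C$, where $f_q$ is a frame with $f_qe_1=\dot\gamma_q(t_0)$.

Let $r\to\infty$ so slowly that the constants below which depend on $r$ are $T^{o(1)}$. Some coordinate cube of side $T^{-3/r}$ contains a set $S$ of $T^{1-o(1)}$ of the frames $f_q$. The mean of $H$ on $S\times S$ is at most $T^{-2+o(1)}$. On the square of this cube, $H$ is within $T^{-3+o(1)}$ of a polynomial $\tilde H$ of degree at most $r$.

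Let $\nu$ be the uniform probability measure on $S$, plus $T^{-3}$ times normalized Lebesgue measure on the cube. Choose an Auerbach basis $P_1,\dots,P_J$ for the polynomials of degree at most $r$ with the $L^1(\nu)$ norm. Thus the $P_i$ have norm one, and $|P|\le\|P\|_{L^1(\nu)}\sum|P_i|$ for each such polynomial $P$. The semialgebraic subset $\hat S=\{\sum|P_i|\le2J\}$ of the cube contains half of $S$. Applying the last inequality to $\tilde H$, in one variable at a time, gives $H\le T^{-2+o(1)}$ on $\hat S\times\hat S$.

By Theorem \ref{thm:YG}, some map $\sigma$ into $\hat S$, with derivatives bounded up to order $r$, has $T^{1-o(1)}$ of the $f_q$ in its image. By \eqref{eq:H} and interpolation, it is a patch.

\smallskip\noindent\emph{Step 2: a patch of least dimension.} Let $d$ be the least dimension of a patch $\sigma$ which, along some subsequence and for some $c>0$, passes within negligible distance of $T^c$ of the $f_q$. Choose corresponding parameters $s_q$. For a small fixed $\delta>0$, some subcube of side about $T^{-2\delta}$ contains $T^{c/2}$ of them. We restrict $\sigma$ to it and rescale it to the unit cube. Put $\xi_t=U_{te_1}d\sigma$. For each multi-index $\beta$ and large $T$, we now have
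\begin{equation}\label{eq:xi}
|\partial^\beta\xi_t|+|\partial^\beta\partial_t\xi_t|\le T^{-\delta(|\beta|+1)}\quad\text{for }0\le t\le3T .
\end{equation}
By Lemma \ref{lem:shadow}, $\Phi^t\sigma(s_q)$ stays within negligible distance of $\Phi^tf_q$ during this time.

Suppose that $|R(e_1,\cdot)|\le T^{-20}$ on the image of $\Phi^t\sigma$ for all $t\le t_1$, where $t_1\le3T$. Then \eqref{eq:structure} gives
\begin{equation}\label{eq:free}
d(\Phi^t\sigma)=\xi_t+O(T^{-18})\quad\text{for }t\le t_1 .
\end{equation}
If this holds with $t_1=3T$, the image of $\Phi^{T-t_0}\sigma$ has diameter $O(T^{-\delta})$, which contradicts \eqref{eq:split}. So there is a first time $t_1\le3T$ at which $|R(e_1,\cdot)|\ge T^{-20}$ somewhere on the image.

\smallskip\noindent\emph{Step 3: the patch is still smooth at time $t_1$.} We claim that
\begin{equation}\label{eq:tame}
\partial^\beta(\Phi^{t_1}\sigma)=O(T^{-\delta|\beta|/2})\quad\text{for each }\beta\ne0,
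\end{equation}
in the charts of a finite atlas of $N$. For $t_1=0$ this is clear, so we may assume \eqref{eq:free}. Define $\psi_t\colon[0,1]^d\to\tilde N$ by
\[
\psi_t(0)=\Phi^t\sigma(0),\qquad\partial_\varrho\big(\psi_t(\varrho s)\big)=\xi_t(\varrho s)s\quad(0\le\varrho\le1).
\]
Then $\psi_0=\sigma$. By \eqref{eq:xi} and smooth dependence on parameters, applied in the variable $T^{-\delta}s$, the $\beta$-derivatives of $\psi_t$ and $\partial_t\psi_t$ are $O(T^{-\delta|\beta|})$. By \eqref{eq:free}, $\Phi^t\sigma=\Phi_b\psi_t$, where $b=(y,B)$ is $O(T^{-18})$ and vanishes at $t=0$. Hence $R_{\psi_t}(e_1,\cdot)=O(T^{-18})$, and \eqref{eq:structure} gives $\partial_t\psi_t=e_1+O(T^{-18})$. So \eqref{eq:bdot} takes the form
\[
\partial_tb=(Be_1,0)+\Theta(t,s,b).
\]
Here $\partial_s^\beta\partial_b^{\beta'}\Theta=O(T^{-\delta|\beta|})$, while $\Theta$ and $\partial_b\Theta$ are $O(T^{-18})$ at $b=0$.

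Fix $m\ge18/\delta$, and use the norm $\|v\|=\sum_{|\beta|\le m}T^{\delta|\beta|/2}\sup|\partial^\beta v|$. Let $v$ be $\Theta$ or $\partial_b\Theta$ at $b=0$. Both $v$ and its derivatives of order $m$ are $O(T^{-18})$, so the intermediate derivatives are too. Taking the geometric mean with the bound $O(T^{-\delta|\beta|})$ gives $\|v\|=O(T^{-9})$. By Taylor's formula in $b$ and the chain rule,
\[
\|\Theta(t,\cdot,b)\|\le C_m(T^{-9}+\|b\|^2)
\]
while $\|b\|$ is small. Integrating as in Lemma \ref{lem:shadow} gives $\|b\|=O(T^{-7})$ up to time $t_1$. As $m$ can be arbitrarily large, \eqref{eq:tame} follows.

\smallskip\noindent\emph{Step 4: lowering the dimension.} Some component $u$ of $R(e_1,\cdot)\circ\Phi^{t_1}\sigma$ has $\sup|u|\ge T^{-20}/C$. It is negligible at the points $s_q$, because the $\gamma_q$ are null. In particular $d>0$. By \eqref{eq:tame}, $u$ differs negligibly from its Taylor polynomial $P$, if we let the degree tend to infinity slowly. Choose a negligible $\eps>0$ with $|P(s_q)|\le\eps$ for all $q$.

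For fixed $a$ and large $T$, the set $\{|P|\le\eps\}$ contains no subcube of side $T^{-a}$. Otherwise, along a subsequence, interpolation on that subcube would make every derivative of $u$ negligible there. By \eqref{eq:tame} and Taylor's formula, $u$ would then be negligible everywhere. It follows that the $s_q$ lie within negligible distance of the set $\{P^2=\eps^2\}$, which has dimension less than $d$. If the degree and the order of smoothness grow slowly enough, Theorem \ref{thm:YG} covers this set by $T^{o(1)}$ maps. Composing one of them with $\sigma$ gives a patch of dimension less than $d$ which passes within negligible distance of $T^{c/3}$ of the $f_q$. This contradicts the choice of $d$. \qed

\subsection{Proof of Theorem \ref{thmB}}

Let $F_0$ be a periodic $k$-flat, with parallel set $F_0\times Y$. The factor $Y$ is bounded. Otherwise $X$ would contain a flat half-space of dimension $k+1$, and hence a $(k+1)$-flat by cocompactness. Fix $L>\operatorname{diam}Y$.

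Suppose that pointed null $k$-flats $F_j$ converge to a flat parallel to $F_0$. We claim that $F_j$ is parallel to $F_0$ for large $j$. We use the argument with large disks from \cite[Lemma 5.1.6]{HK}. If the claim fails, the convex function $d(\cdot,F_0)$ is unbounded on $F_j$ along a subsequence. Take the largest ball about the base point of $F_j$ on which it is at most $L$. The radii tend to infinity, and the value $L$ is attained on the boundary. Move such a boundary point into a compact set by a translation of $F_0$ in $\Gamma$, and pass to a limit. We obtain a null $k$-flat $F'$ such that $d(\cdot,F_0)\le L$ on a half-space of $F'$, with equality at a boundary point $p$. By Proposition \ref{prop:asym}, the distance is constant on each line through $p$ which enters the half-space. So it equals $L$ on all of $F'$. Thus $F'$ is parallel to $F_0$ at distance $L$, which is impossible.

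By the claim, the frames in $\cF_k$ whose flats are parallel to periodic ones form an open invariant set. Since $\Gamma$ contains no $\Z^{k+1}$, Proposition \ref{prop:close} shows that the complement contains no minimal set. So the complement is empty. The claim also shows that the $\Gamma$-orbit of the parallel class is locally constant on the compact set $\cF_k$. Hence there are finitely many such orbits. Their periodic representatives are null by Lemma \ref{lem:null}(b). \qed

\section{A fat flat with no closed null flat}\label{sec:example}

We prove Theorem \ref{thmD} by modifying Heintze's double of a cusped hyperbolic manifold. Choose positive, even, smooth functions $\sigma,\tau$ on $\R$ such that:
\begin{itemize}
\item $\tau=1$ on $[0,2]$, $\sigma''>0$ on $[0,1)$, and $\sigma''=0$ on $[1,2]$;
\item $\sigma'',\tau''>0$ on $(2,\infty)$, and $\sigma=\tau=e^r$ for $r\ge r_1$.
\end{itemize}
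This is possible for large $r_1$. Take an orientable finite volume hyperbolic $3$-manifold with one cusp. Write a neighborhood of the cusp as $(-\infty,r_1+1]\times T^2$, with metric $dr^2+e^{2r}(dx^2+dy^2)$. Choose the Euclidean coordinates so that the $x$-lines are dense in $T^2$. Remove the part $r<0$, put the metric
\[
dr^2+\tau(r)^2dx^2+\sigma(r)^2dy^2
\]
on $0\le r\le r_1$, and double along $r=0$. Call the resulting closed manifold $M_0$.

In the neck, the curvature operator is diagonal in the coordinate planes, with sectional curvatures $-\tau''/\tau$, $-\sigma''/\sigma$ and $-\sigma'\tau'/(\sigma\tau)$. So $M_0$ is nonpositively curved, and it is negatively curved outside the region $|r|\le2$. The universal cover of that region is a product $\R\times Y$, where $\R$ is the $x$-direction and $Y$ has metric $dr^2+\sigma^2dy^2$. The part $1<r<2$ is flat, so the $x$-lines in it are fat.

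A null geodesic must stay in $|r|\le2$. The only complete geodesic in $Y$ is $r=0$, since $|r|$ is convex along geodesics and $\sigma'\ne0$ for $r\ne0$. Along $r=0$ the curvature of $Y$ is negative. Hence the null geodesics of $M_0$ are exactly the $x$-lines with $|r|\le2$, and none of them is closed. This proves the case $k=1$.

In general, take the product of $M_0$ with a flat $(k-1)$-torus. Its null $k$-flats are the products of these $x$-lines with $\R^{k-1}$. Some of them are fat, and none is periodic. \qed

\end{document}
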